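\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\ms}{\mathsf}
\newcommand{\mc}{\mathcal}
\newcommand{\G}{\ms G}
\newcommand{\gp}{\mathbf F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Des}{\operatorname{Des}}
\newcommand{\vol}{\operatorname{vol}}

\title[Approximating surface groups in lattices]{Approximating surface group representations\\ in uniform lattices}
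\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a representation of a closed surface group in a locally compact group $\G$ can be moved into any given uniform lattice, by passing to a finite cover and making an arbitrarily small perturbation. This holds for all representations if $\G$ is totally disconnected, and for all representations with discrete centralizer if $\G$ is a semisimple Lie group. An example in $\ms{SU}(1,2)$ shows that some hypothesis is needed. This answers a question of Bowen. The Kahn--Markovic surface subgroup theorem and the Ehrenpreis conjecture are the cases of Fuchsian representations in $\ms{PSL}_2(\mathbb C)$ and $\ms{PSL}_2(\mathbb R)$. Our proof uses neither mixing nor pairs of pants, and needs no flip assumption. We deduce that uniform lattices in simple non-archimedean groups of rank at least $11$ contain surface groups.
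\end{abstract}
\maketitle

\section{Introduction}

Among our results, the following takes the fewest definitions to state.

\begin{theo}\label{A}
Let $k$ be a non-archimedean local field and $n\geq 11$. Every uniform lattice in $\ms{SL}_n(k)$ contains a surface group.
\end{theo}

A \emph{surface group} is here the fundamental group of a closed orientable hyperbolic surface. Theorem \ref{A} comes from an approximation theorem, Theorem \ref{B}, which is our main result and which applies to real Lie groups as well.

Kahn and Markovic found surface groups in all uniform lattices of $\ms{PSL}_2(\mathbb C)$ \cite{KM1}, and then proved the Ehrenpreis conjecture \cite{KM2}. The other groups of rank one were treated by Hamenst\"adt \cite{Ham} and Kahn--Rao \cite{KR}. Kahn, Labourie and Mozes \cite{KLM} reached higher rank under a \emph{flip assumption}, which excludes the split real groups; for work on these, see \cite{Aud,Gtwo}. The surfaces of \cite{KM1,KM2,Ham,KR,KLM} are nearly Fuchsian, and are assembled from pairs of pants supplied by exponential mixing. In $\ms{PSL}_2(\mathbb C)$, Rao \cite{Rao} replaced the Fuchsian model by any quasi-Fuchsian group of genus two.

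Over a non-archimedean local field there is no Fuchsian model. Even the existence of a discrete hyperbolic subgroup which is not virtually free, in some semisimple group over such a field, is recorded as open by Tsouvalas \cite{Tso}.

\subsection{Perturbations}
We use the framework of Bowen \cite{Bow}. Let $\G$ be a locally compact second countable group and $\Gamma$ a uniform lattice in $\G$. Let $\Sigma$ be a group with a finite generating set $\mc S$, and $\rho:\Sigma\to\G$ a representation. Given a neighborhood $U$ of the identity, a \emph{$U$-perturbation} of $\rho$ is a map $\phi:\Sigma\to\G$ such that $\phi(1)=1$ and
$$
\phi(\gamma s)\in\phi(\gamma)\rho(s)U\qquad\text{for all }\gamma\in\Sigma,\ s\in\mc S .
$$
We call $\phi$ a \emph{$U$-approximation in $\Gamma$} if moreover there are a finite index subgroup $\Sigma'$ of $\Sigma$ and a representation $\rho':\Sigma'\to\Gamma$, the \emph{monodromy}, such that
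$$
\phi(\gamma'\gamma)=\rho'(\gamma')\phi(\gamma)\qquad\text{for all }\gamma'\in\Sigma',\ \gamma\in\Sigma .
$$
In geometric terms, the flat connection defined by $\rho$ is pulled back to a finite cover, and then changed by a uniformly small amount so that its holonomy lies in $\Gamma$. We say that $\rho$ is \emph{approximable in $\Gamma$} if it has a $U$-approximation in $\Gamma$ for every $U$.

Bowen proved that all representations of free groups are approximable, and asked whether the same is true of surface groups \cite[after Theorem 1.1]{Bow}.

\subsection{An approximation theorem}

\begin{theo}{\sc[Approximation]}\label{B}
Let $\G=\ms L\times\ms D$, where $\ms L$ is a real Lie group and $\ms D$ is totally disconnected. Either factor may be trivial. Let $\rho$ be a representation of a surface group in $\G$, such that $\Ad\circ\rho$ fixes no nonzero linear form on the Lie algebra of $\ms L$.

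Then $\rho$ is approximable in every uniform lattice of $\G$.
\end{theo}

For a totally disconnected group the hypothesis is empty. For a semisimple Lie group it says that the centralizer of $\rho$ is discrete, which is the case when $\rho$ is Zariski dense. The representation need not be discrete or faithful, and the lattice need not be irreducible.

Approximability passes to limits. With the flexibility theorem of Kim and Pansu \cite{KP}, this gives the first half of the next statement.

\begin{theo}{\sc[Classical groups]}\label{C}
Let $\G$ be a simple real form of $\ms{SL}_n(\mathbb C)$, $\ms{SO}_n(\mathbb C)$ or $\ms{Sp}_{2n}(\mathbb C)$. A representation $\rho$ of a surface group in $\G$ is approximable in every uniform lattice, except possibly when $\G$ is Hermitian, not of tube type, and $\rho$ is maximal.

The exception cannot be removed: there is a uniform lattice of $\ms{SU}(1,2)$ in which no maximal representation is approximable.
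\end{theo}

\subsection{Anosov representations and Sullivan maps}
To obtain subgroups, we apply Theorem \ref{B} to representations whose perturbations remain injective. Anosov representations \cite{Lab,GW} are of this kind. Let $\G$ be a semisimple real Lie group, $\ms P$ a parabolic subgroup conjugate to its opposite, and $d$ a Riemannian distance on $\gp=\G/\ms P$.

\begin{theo}{\sc[Prescribing the limit curve]}\label{D}
Let $\Gamma$ be a uniform lattice in $\G$, and $\rho$ a $\ms P$-Anosov representation of a surface group $\Sigma$, with limit map $\xi:\partial_\infty\Sigma\to\gp$. Assume that $\rho$ has discrete centralizer, or more generally is approximable in $\Gamma$.

Then for every $\zeta>0$, there are a finite index subgroup $\Sigma'$ of $\Sigma$ and a $\ms P$-Anosov representation $\rho':\Sigma'\to\Gamma$ whose limit map $\xi'$ has the following property. For every $\gamma\in\Sigma$ there is $g_\gamma\in\G$ such that
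$$
d\big(g_\gamma\,\xi'(\gamma z),\,\xi(z)\big)\leq\zeta\qquad\text{for all }z\in\partial_\infty\Sigma .
$$
\end{theo}

Thus $\xi'$ looks like $\xi$ at every place and every scale. Suppose that $\rho$ is Fuchsian for an $\mathfrak{sl}_2$-triple with compact centralizer. Since $\Sigma$ acts cocompactly on triples of distinct points, the conclusion says that $\xi'$ is $C\zeta$-Sullivan in the sense of \cite{KLM}, where $C$ is independent of $\zeta$. The quantitative theorem of \cite{KLM} therefore holds without the flip assumption for all triples with finite centralizer, such as the principal triples of split groups, and for all those covered by Theorem \ref{C}.

For $\G=\ms{PSL}_2(\mathbb R)$, the map $\xi'$ is a nearly M\"obius quasisymmetric conjugacy between finite index subgroups of two given cocompact Fuchsian groups. This is the Ehrenpreis conjecture. For $\G=\ms{PSL}_2(\mathbb C)$ we recover \cite{KM1}, and may now take as a model a quasi-Fuchsian group of any genus.

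\subsection{Totally disconnected groups}
A circle does not embed in a totally disconnected flag variety, so Anosov surface groups are not available here. We construct instead an explicit surface group in $\ms{SL}_{11}(k)$ whose perturbations remain injective. This gives the following extension of Theorem \ref{A}.

\begin{theo}{\sc[Non-archimedean lattices]}\label{E}
Let $\mathbf G$ be a connected semisimple group over a non-archimedean local field $k$. Assume that its relative root system has an irreducible component of rank at least $11$, or of type $A_{10}$. Then every uniform lattice in $\mathbf G(k)$ contains an undistorted surface group.
\end{theo}

Recall that in characteristic zero all lattices in $\mathbf G(k)$ are uniform. The number $11$ comes from our model, and we do not know what happens in lower rank.

The last application concerns Gromov's question on surface subgroups of hyperbolic groups.

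\begin{theo}{\sc[Hyperbolic graphs]}\label{F}
Let $\mc X$ be a connected, locally finite, Gromov hyperbolic graph. Assume that some surface group acts on $\mc X$ with an orbit map which is a quasi-isometric embedding. Then every uniform lattice in $\operatorname{Aut}(\mc X)$ contains a quasiconvex surface group.
\end{theo}

\subsection{A tool: random relations and periodic walks}
The group $\Sigma$ acts through $\rho$ on $\Gamma\backslash\G$, preserving a probability measure, and we are looking for a finite approximate orbit. For a free group, Bowen turns the measure into a positive solution of finitely many linear equations with integer coefficients. An integer solution then tells him how to assemble a finite graph. For a surface, the same procedure assembles polygons, but the resulting cover is branched at the vertices.

We cut the surface along a simple closed curve, so that all vertices lie on the boundary. Branching disappears, and the problem becomes that of matching the boundary circles. They can be matched if the curve acts with finite order, and we arrange this in three steps.

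First, we make the holonomy of the curve random, and let the other handles absorb the error in the surface relation. Second, we show that a step of the resulting random walk on $\Gamma\backslash\G$ has \emph{exactly} the law of a step of some periodic process. Third, we attach states of this process to the vertices of the polygon, as independently as possible. Only the law of one step matters, and the gluing equations hold exactly. No imbalance is left to correct, which is why neither a flip nor the good pants homology of \cite{KM2} is required.

Several ingredients have earlier sources. Besides \cite{Bow}, gluing equations for surfaces with prescribed boundary appear in Calegari \cite{Cal}, and Woodhouse \cite{Woo} solves gluing equations for graphs with fins by means of Haar measure. Our second step uses Nummelin's splitting of a Markov kernel \cite{Num}. The method gives no bound on the index of $\Sigma'$, and does not apply to non-uniform lattices.

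\subsection{Plan of the article}
\begin{enumerate}
\item Section \ref{sec:prel} reduces approximability to the existence of finite orbits.
\item Sections \ref{sec:rel}, \ref{sec:walk} and \ref{sec:glue} carry out the three steps above.
\item Sections \ref{sec:anosov} and \ref{sec:model} show that perturbations remain injective, for Anosov representations and for the non-archimedean model respectively.
\item Section \ref{sec:wrap} assembles the proofs. The example in $\ms{SU}(1,2)$ is in the Appendix.
\end{enumerate}

\section{Preliminaries: perturbations and finite orbits}\label{sec:prel}

This section fixes notation and makes two elementary reductions. We write $X=\Gamma\backslash\G$, with base point $o=\Gamma$ and $\G$-invariant probability measure $m$. Unless stated otherwise, \emph{neighborhood} means neighborhood of the identity. We put $[a,b]=aba^{-1}b^{-1}$. From now on $\Sigma$ is a surface group, and \emph{standard generators} are those of a presentation
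$$
\Sigma=\langle a_1,b_1,\dots,a_g,b_g\mid [a_1,b_1]\cdots[a_g,b_g]\rangle .
$$

\subsection{Permanence properties}
Let $S\subset\Sigma$ be finite and let $V$ be a neighborhood. By continuity of the group operations, if $U$ is small enough then every $U$-perturbation $\phi$ of $\rho$ satisfies
\begin{equation}\label{eq:local}
\phi(\gamma\delta)\in\phi(\gamma)\rho(\delta)V\qquad\text{for all }\gamma\in\Sigma,\ \delta\in S .
\end{equation}
In particular, approximability does not depend on the generating set.

\begin{lemma}{\sc[Limits and covers]}\label{lem:perm}
A limit of representations approximable in $\Gamma$ is approximable in $\Gamma$. If the restriction of $\rho$ to a finite index subgroup is approximable in $\Gamma$, so is $\rho$.
\end{lemma}

\begin{proof}
If $\rho_1(s)\in\rho(s)V$ for all $s\in\mc S$, then a $V$-approximation of $\rho_1$ is a $V^2$-approximation of $\rho$. This gives the first assertion.

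For the second, write $\Sigma=\bigsqcup_{r\in R}\Sigma_1r$ with $R$ finite and $1\in R$. Given an approximation $\phi_1$ of $\rho|_{\Sigma_1}$, put $\phi(\gamma r)=\phi_1(\gamma)\rho(r)$. This map is equivariant under the monodromy of $\phi_1$. If $rs=\delta r'$ with $\delta\in\Sigma_1$ and $r'\in R$, then
$$
\phi(\gamma rs)=\phi_1(\gamma\delta)\rho(r'),\qquad \phi(\gamma r)\rho(s)=\phi_1(\gamma)\rho(\delta)\rho(r').
$$
Only finitely many $\delta$ and $r'$ occur, so we conclude by applying \eqref{eq:local} to $\phi_1$.
\end{proof}

\subsection{Finite orbits}
Let $\mc S$ be a set of standard generators.

\begin{definition}{\sc[Finite orbit]}
A \emph{finite $U$-orbit} of $\rho$ is a finite right $\Sigma$-set $Y$ together with a map $f:Y\to X$, whose image contains $o$, such that $f(ys)\in f(y)\rho(s)U$ for all $y\in Y$ and $s\in\mc S$.
\end{definition}

\begin{lemma}\label{lem:orbit}
If $\rho$ has a finite $U$-orbit for every $U$, then $\rho$ is approximable in $\Gamma$.
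\end{lemma}

\begin{proof}
Since $X$ is compact and $\Gamma$ is discrete, there is a neighborhood $V$ in which no nontrivial element fixes a point of $X$. Given a finite $U$-orbit, choose $c(y,s)\in\rho(s)U$ with $f(ys)=f(y)c(y,s)$. Extend $c$ to the free group on $\mc S$ by the rule $c(y,ww')=c(y,w)c(yw,w')$.

If $w$ is the surface relator, then $c(y,w)$ fixes $f(y)$, and lies in $V$ when $U$ is small enough. Hence $c(y,w)=1$ for all $y$, and $c$ descends to $Y\times\Sigma$. Choose $y_0$ with $f(y_0)=o$ and put $\phi(\gamma)=c(y_0,\gamma)$. This is a $U$-perturbation. If $\gamma'$ stabilizes $y_0$, then $\phi(\gamma'\gamma)=\phi(\gamma')\phi(\gamma)$ and $o\,\phi(\gamma')=o$, that is, $\phi(\gamma')\in\Gamma$.
\end{proof}

\section{Random relations}\label{sec:rel}

Every generator occurs twice in the surface relator. In this section we replace its two occurrences by two random elements of $\G$, which need only agree in law. The lattice plays no role.

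\subsection{Definition and main result}

\begin{definition}{\sc[Random relation]}\label{def:rel}
Let $\mc S$ be a set of standard generators. A \emph{$U$-random relation} for $\rho$ is a family of $\G$-valued random variables $(s^+,s^-)_{s\in\mc S}$, on a common probability space, such that
\begin{enumerate}
\item\label{r1} $\prod_{i=1}^g a_i^+b_i^+(a_i^-)^{-1}(b_i^-)^{-1}=1$;
\item\label{r2} for each $s$, the variables $s^+$ and $s^-$ take values in $\rho(s)U$ and have the same law;
\item\label{r3} $a_1^\pm=\rho(a_1)$ and $a_2^\pm=\rho(a_2)$ are constant;
\item\label{r4} $b_1^+$ and $b_1^-$ are independent, and uniformly distributed for Haar measure on $\rho(b_1)W$, where $W$ is some relatively compact open neighborhood.
\end{enumerate}
\end{definition}

\begin{proposition}{\sc[Existence of random relations]}\label{pro:rel}
Let $\rho$ be as in Theorem \ref{B}. Then $\Sigma$ has a finite index subgroup, with a set of standard generators, on which $\rho$ admits a $U$-random relation for every $U$.
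\end{proposition}

We prove this in paragraph \ref{sec:proofrel}, after three lemmas.

\subsection{The Lie factor}
We first set aside two handles without creating invariant vectors.

\begin{lemma}{\sc[Two spare handles]}\label{lem:spare}
Let $\Sigma$ act linearly on a finite dimensional real vector space $E$, with no nonzero fixed vector. Then some finite index subgroup has standard generators $(a_i,b_i)_{1\leq i\leq g}$, with $g\geq3$, such that $a_3,b_3,\dots,a_g,b_g$ have no common nonzero fixed vector.
\end{lemma}

\begin{proof}
Write the relator of $\Sigma$ as $[u,v]w$, where $w$ is the product of the commutators of the set $\mc T$ of remaining generators. Put $w_j=u^jwu^{-j}$. Consider the morphism to $\mathbb Z/n$ which sends $u$ to $1$ and the other generators to $0$. Since $uvu^{-1}=w^{-1}v$, the Reidemeister--Schreier procedure shows that its kernel has standard generators $u^n$, $v$ and $u^j\mc Tu^{-j}$ for $0\leq j<n$, with relator
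$$
[u^n,v]\,w_0w_1\cdots w_{n-1}.
$$

Let $E_l$ be the subspace fixed by $v$ and by $u^j\mc Tu^{-j}$ for $0\leq j\leq l$. It is also fixed by $uvu^{-1}$, so $E_{l+1}=E_l\cap uE_l$. Choose $l$ with $E_{l+1}=E_l$. Then $u$ preserves $E_l$, and by hypothesis does not have the eigenvalue $1$ there. The same is true of $u^n$ when $n$ is a large prime.

Take such an $n$ with $n\geq l+3$. The generators in the last two commutators of the relator are not used in the definition of $E_l$. A cyclic permutation of the relator brings these two commutators to the front.
\end{proof}

The next lemma goes back to Goldman \cite{Gol}.

\begin{lemma}{\sc[Submersion]}\label{lem:sub}
Let $\ms L$ be a Lie group with Lie algebra $\mathfrak l$. The map $(A_i,B_i)_i\mapsto\prod_i[A_i,B_i]$ from $\ms L^{2r}$ to $\ms L$ is a submersion at every point whose coordinates fix no common nonzero linear form on $\mathfrak l$.
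\end{lemma}

\begin{proof}
Let $C_i=\prod_{j<i}[A_j,B_j]$. In the right trivializations, the differential sends $(X_i,Y_i)_i$ to
$$
\sum_i\Ad(C_i)\Big(\big(1-\Ad(A_iB_iA_i^{-1})\big)X_i+\big(\Ad(A_i)-\Ad[A_i,B_i]\big)Y_i\Big).
$$
Let $\theta$ be a linear form vanishing on the image. If $\theta$ is fixed by $A_j$ and $B_j$ for all $j<i$, the formula shows that it is fixed by $A_iB_iA_i^{-1}$ and by $[A_i,B_i]A_i^{-1}=A_iB_iA_i^{-1}(A_iB_i)^{-1}$. It is then fixed by $A_iB_i$, hence by $A_i$ and $B_i$. By induction $\theta$ is fixed by all the coordinates, so $\theta=0$.
\end{proof}

\subsection{The totally disconnected factor}
Here a shadowing property replaces the implicit function theorem.

\begin{lemma}{\sc[Shadowing]}\label{lem:shadow}
Let $\ms D$ be locally compact and totally disconnected, and let $h\in\ms D$. Every neighborhood contains a compact open subgroup $\ms K$ with the following property. For all $n$ and all $u_1,\dots,u_n\in\ms K$, there are $y_0,\dots,y_n\in\ms K$ such that
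$$
y_{j-1}=u_j\,h\,y_j\,h^{-1}\qquad\text{for }1\leq j\leq n .
$$
\end{lemma}

\begin{proof}
For a compact open subgroup $\ms K$, put $\ms K_\pm=\bigcap_{i\geq0}h^{\pm i}\ms Kh^{\mp i}$. By van Dantzig's theorem and \cite[Lemma 1]{Wil}, every neighborhood contains a compact open subgroup such that $\ms K=\ms K_+\ms K_-$.

We argue by induction on $n$. Let $y_0,\dots,y_n$ solve the first $n$ equations, and write $u_{n+1}^{-1}y_n=\kappa_+\kappa_-^{-1}$ with $\kappa_\pm\in\ms K_\pm$. The elements $y_j\,h^{n-j}\kappa_-h^{j-n}$ lie in $\ms K$ and still solve the first $n$ equations. Together with $y_{n+1}=h^{-1}\kappa_+h\in\ms K$, they solve the next one.
\end{proof}

\subsection{Proof of Proposition \ref{pro:rel}}\label{sec:proofrel}
Apply Lemma \ref{lem:spare} to the dual of the Lie algebra of $\ms L$, and replace $\Sigma$ by the resulting subgroup. An independent pair of random relations in $\ms L$ and in $\ms D$ is a random relation in $\ms L\times\ms D$. We may thus treat the two factors separately.

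In both cases, let $w^+$ and $w^-$ be independent and uniformly distributed in a small neighborhood $W\subset U$. Put $b_1^\pm=\rho(b_1)w^\pm$, and $s^\pm=\rho(s)$ for $s=a_1,a_2,b_2$. Conditions \ref{r3} and \ref{r4} hold, and \ref{r1} takes the form
\begin{equation}\label{eq:absorb}
\prod_{i\geq3}a_i^+b_i^+(a_i^-)^{-1}(b_i^-)^{-1}=u(w^+,w^-)\prod_{i\geq3}[\rho(a_i),\rho(b_i)],
\end{equation}
where $u$ is a continuous function with $u(1,1)=1$.

\subsubsection{The case of $\ms L$}
By Lemma \ref{lem:sub}, the product of commutators has a continuous local section through the point $(\rho(a_i),\rho(b_i))_{i\geq3}$. For $W$ small, this section solves \eqref{eq:absorb} with $s^+=s^-\in\rho(s)U$ for all the remaining generators $s$.

\subsubsection{The case of $\ms D$}
Write $a=\rho(a_3)$ and $h=a\rho(b_3)a^{-1}$. We look for a solution with $a_3^+=ya$ and $a_3^-=y'a$, and with $s^\pm=\rho(s)$ for the other remaining generators. Equation \eqref{eq:absorb} becomes
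\begin{equation}\label{eq:rec}
y=u(w^+,w^-)\,h\,y'\,h^{-1}.
\end{equation}
Take $\ms K$ as in Lemma \ref{lem:shadow} with $\ms Ka\subset aU$. Take for $W$ a compact open subgroup with $u(W\times W)\subset\ms K$.

Let $(w_j^+,w_j^-)_{1\leq j\leq n}$ be independent copies of $(w^+,w^-)$, and put $u_j=u(w_j^+,w_j^-)$. Lemma \ref{lem:shadow} provides $y_0,\dots,y_n$. They can be chosen measurably, because a continuous surjection between compact metrizable spaces has a Borel section. Let $J$ be uniform in $\{1,\dots,n\}$ and independent of the rest. The quadruple $(w_J^+,w_J^-,y_{J-1},y_J)$ satisfies \eqref{eq:rec}, and its first two entries are independent and uniform in $W$. The laws of its last two entries differ by at most $1/n$ on every Borel set.

Let $n\to\infty$ and take a weak limit point of the law of this quadruple in the compact space $W^2\times\ms K^2$. We obtain a solution of \eqref{eq:rec} in which $y$ and $y'$ lie in $\ms K$ and have the same law. \qed

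\section{Periodic walks}\label{sec:walk}

We now return to the lattice. We show that one step of a random walk on $X$ cannot be told apart from one step of a suitable periodic process.

\subsection{Main result}
Let $b\in\G$ and let $W$ be a relatively compact open neighborhood. Let $\mu$ be the law on $X\times X$ of $(z,zbw)$, where $z$ has law $m$, and $w$ is uniform in $W$ and independent of $z$. Both marginals of $\mu$ are equal to $m$.

\begin{proposition}{\sc[Periodic walk]}\label{pro:walk}
There are a standard probability space $(\Omega,\PP)$, a measure preserving transformation $\sigma$ of $\Omega$ of finite order, and a measurable map $x:\Omega\to X$, such that $(x(\omega),x(\sigma\omega))$ has law $\mu$.
\end{proposition}

\subsection{Proof of Proposition \ref{pro:walk}}

\subsubsection{Splitting}
Choose a finite Borel partition of $X$ such that $z'\in zW$ whenever $z$ and $z'$ lie in the same cell. We ignore cells of measure zero. Let $\mu_0$ be the law of $(z,z')$, where $z$ has law $m$, and $z'$ is drawn from $m$ conditioned on the cell of $zb$. Both marginals of $\mu_0$ are $m$.

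Normalize Haar measure on $\G$ so that it locally agrees with $m$. Let $A$ be the cell of $zb$. Given $z$, the law of $zbw$ dominates $\vol(W)^{-1}m|_{zbW}$, hence also $\vol(W)^{-1}m|_A$. Choose an integer $n\geq2$ such that $n\,m(A)\geq\vol(W)$ for all cells $A$. Then $\mu_0\leq n\mu$, so that
\begin{equation}\label{eq:split}
\mu=\tfrac1n\,\mu_0+\tfrac{n-1}n\,\mu_1 ,
\end{equation}
where $\mu_1$ is a probability measure whose marginals are both $m$.

\subsubsection{Blocks}
A \emph{block} is a stationary Markov chain $(z_1,\dots,z_n)$ whose consecutive pairs have law $\mu_1$. Its \emph{type} is the pair $(A,B)$ of cells containing $z_1$ and $z_nb$. Let $q(A,B)$ be the probability of this type. Then $\sum_Bq(A,B)=m(A)$ and $\sum_Aq(A,B)=m(B)$.

Consider the finite directed graph whose vertices are the types, with an edge from $(A,B)$ to $(B,C)$ of weight
\begin{equation}\label{eq:circ}
q(A,B)\,q(B,C)\,/\,m(B).
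\end{equation}
At the vertex $(A,B)$, the incoming weights and the outgoing weights both add up to $q(A,B)$. The system of weights is therefore a positive combination of directed cycles.

Let $N\geq2$ be a common multiple of the lengths of these cycles. Pick a cycle together with a starting point on it, each such pair having as probability the coefficient of the cycle. We obtain a random sequence of types $(\tau_j)_{j\in\mathbb Z/N}$ whose law is shift invariant. The pair $(\tau_j,\tau_{j+1})$ has law \eqref{eq:circ}, and $\tau_j$ has law $q$.

\subsubsection{Concatenation}
Given $(\tau_j)$, draw $N$ independent blocks, the $j$-th being conditioned to have type $\tau_j$. Concatenate them into an element of $\Omega=X^{\mathbb Z/nN}$, and apply an independent uniform random shift. Let $\PP$ be the resulting law, $\sigma$ the shift and $x$ the coordinate of index $0$.

Since $\tau_j$ has law $q$, two consecutive points of the same block have law $\mu_1$. Consider now the last point $z$ of a block and the first point $z'$ of the next one, and let $(A,B)$ and $(B,C)$ be the two types. Given $B$, the cells $A$ and $C$ are independent by \eqref{eq:circ}, with laws $q(\cdot,B)/m(B)$ and $q(B,\cdot)/m(B)$. So given $B$, the points $z$ and $z'$ are independent, and their laws are $m$ conditioned on $zb\in B$ and on $z'\in B$ respectively. Hence $(z,z')$ has law $\mu_0$.

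One step in $n$ is of this second kind. The proposition follows from \eqref{eq:split}. \qed

\section{Tiles and gluing}\label{sec:glue}

In this section we combine a random relation with a periodic walk to build a finite cover of the surface.

\subsection{Main result}

\begin{theorem}{\sc[Gluing]}\label{theo:glue}
Let $\Gamma$ be a uniform lattice in a locally compact second countable group $\G$. If $\rho$ admits a $U$-random relation for every $U$, for some fixed set of standard generators, then $\rho$ is approximable in $\Gamma$.
\end{theorem}

We fix a symmetric neighborhood $U$ and a $U$-random relation. We let $(\Omega,\PP,\sigma,x)$ be given by Proposition \ref{pro:walk}, for $b=\rho(b_1)$ and the set $W$ of condition \ref{r4}. We call the elements of $\Omega$ \emph{states}, and $x(\omega)$ the \emph{position} of $\omega$.

\subsection{A random polygon}
Let $\Pi$ be the $4g$-gon with vertices $v_0,\dots,v_{4g-1}$, whose boundary reads the surface relator starting from $v_0$. Each generator $s$ labels two sides, which we orient as $s$ and also denote by $s^+$ and $s^-$. The first five sides are
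$$
v_0\xrightarrow{\ a_1^+\ }v_1\xrightarrow{\ b_1^+\ }v_2\xleftarrow{\ a_1^-\ }v_3\xleftarrow{\ b_1^-\ }v_4\xrightarrow{\ a_2^+\ }v_5 .
$$
No other side meets $\{v_1,v_2,v_3,v_4\}$.

\begin{proposition}{\sc[Matching laws]}\label{pro:match}
There are random states $\omega_j$, attached to the vertices $v_j$, such that
\begin{enumerate}
\item\label{m1} if a side $s^\pm$ goes from $v_i$ to $v_j$, then $x(\omega_j)\in x(\omega_i)\rho(s)U$ almost surely;
\item\label{m2} $\omega_1$ and $\omega_4$ have law $\PP$, while $\omega_2=\sigma\omega_1$ and $\omega_3=\sigma\omega_4$;
\item\label{m3} for $s\neq b_1$, the ordered pair of states at the ends of $s^+$ has the same law as the ordered pair at the ends of $s^-$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first choose the positions. Let $y_0$ have law $m$ and be independent of the random relation. By condition \ref{r1} of Definition \ref{def:rel}, we can define points $y_j$ so that $y_j=y_is^\pm$ whenever the side $s^\pm$ goes from $v_i$ to $v_j$. Since $m$ is invariant, each single $y_j$ has law $m$ and is independent of the random relation. In particular $(y_1,y_2)$ and $(y_4,y_3)$ have law $\mu$.

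Let $\PP_y$ be the conditional law of $\omega$ given $x(\omega)=y$. Let $\PP_{y,y'}$ be its conditional law given $x(\omega)=y$ and $x(\sigma\omega)=y'$. Given the random relation and the positions, draw independently
$$
\omega_1\ \text{from }\PP_{y_1,y_2},\qquad \omega_4\ \text{from }\PP_{y_4,y_3},\qquad \omega_j\ \text{from }\PP_{y_j}\ \text{ for }j\notin\{1,2,3,4\},
$$
and put $\omega_2=\sigma\omega_1$ and $\omega_3=\sigma\omega_4$. By Proposition \ref{pro:walk}, the states $\omega_1$ and $\omega_4$ have law $\PP$, and $x(\omega_j)=y_j$ almost surely for all $j$. This gives \ref{m1} and \ref{m2}. Since $\sigma$ preserves $\PP$, every $\omega_j$ has law $\PP$. Its conditional law given $y_j$ alone is therefore $\PP_{y_j}$.

Let $s\neq b_1$, and let $\nu_s$ be the common law of $s^+$ and $s^-$. We claim that the pair of states on either side labeled $s$ has law
\begin{equation}\label{eq:pair}
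\int_\G\int_X\PP_y\otimes\PP_{yh}\ {\rm d}m(y)\,{\rm d}\nu_s(h).
\end{equation}
This holds by construction for the sides which avoid $v_1,\dots,v_4$. There remain $a_1^+$, $a_2^+$ and $a_1^-$. These three variables are constant, so the position at one end determines the position at the other. It is thus enough to check that the two states are independent given this position.
\begin{itemize}
\item For $a_1^+$: given $y_1$, the state $\omega_0$ is drawn from $\PP_{y_1\rho(a_1)^{-1}}$, independently of everything else.
\item For $a_2^+$: given $y_4$, the state $\omega_5$ is drawn from $\PP_{y_4\rho(a_2)}$, independently of everything else.
\item For $a_1^-$: given $y_2$, and hence $y_3$, the states $\omega_2$ and $\omega_3$ are obtained by independent draws from the points $y_1=y_2(b_1^+)^{-1}$ and $y_4=y_3(b_1^-)^{-1}$ respectively. The three variables $y_2$, $b_1^+$ and $b_1^-$ are mutually independent, so $\omega_2$ and $\omega_3$ are independent given $y_2$.
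\end{itemize}
This proves \eqref{eq:pair}, hence \ref{m3}.
\end{proof}

\subsection{Proof of Theorem \ref{theo:glue}}

\subsubsection{Names and tiles}
Choose a finite Borel partition $\mc B$ of $X$, and a center $p_B$ for each cell $B$, such that $B\subset p_BU$. We arrange that one cell is a neighborhood of $o$ with center $o$.

Let $M$ be the order of $\sigma$. The \emph{name} of a state $\omega$ is the element of $\mc B^{\mathbb Z/M}$ which lists the cells of the points $x(\sigma^j\omega)$. There are finitely many names, and $\sigma$ acts on them by the shift. For a name $\alpha$, let $p(\alpha)$ be the center of its cell of index $0$.

A \emph{tile} is a copy of $\Pi$ with a name at each vertex, such that this list of names occurs with positive probability for the states of Proposition \ref{pro:match}. If a side $s^\pm$ of a tile goes from the name $\alpha$ to the name $\beta$, then
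\begin{equation}\label{eq:edge}
p(\beta)\in p(\alpha)\,U\rho(s)U^2 ,
\end{equation}
and $\beta=\sigma\alpha$ when $s=b_1$. Some tile has a vertex whose name $\alpha$ satisfies $p(\alpha)=o$.

Consider the following conditions on a system of weights on the tiles.
\begin{enumerate}
\item[(a)] For $s\neq b_1$ and all names $\alpha,\beta$, the tiles showing $(\alpha,\beta)$ on $s^+$ have the same total weight as those showing $(\alpha,\beta)$ on $s^-$.
\item[(b)] For every name $\alpha$, the tiles showing $\alpha$ at $v_1$ have the same total weight as those showing $\alpha$ at $v_4$.
\end{enumerate}
These are finitely many homogeneous linear equations with integer coefficients. By Proposition \ref{pro:match}, the probabilities of the tiles form a positive solution. Rational solutions are dense among real ones, so there is a solution in positive integers. We take that many copies of each tile.

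\subsubsection{A cover of the cut surface}
Let $S$ be the closed surface obtained from $\Pi$ by identifying $s^+$ with $s^-$ for all $s$. Let $F$ be obtained by doing so only for $s\neq b_1$. Thus $F$ is $S$ cut along the simple closed curve $b_1$, which passes through the only vertex of $S$. The surface $F$ has two boundary circles $\partial^\pm F$, the images of the sides $b_1^\pm$, and two vertices, one on each circle.

By (a), for each $s\neq b_1$ we can glue the sides $s^+$ of our tiles bijectively to their sides $s^-$, respecting orientations and names. Call the result $F'$. A vertex of $F$ has a half-disc neighborhood made of corners arranged in a row, so there is no closing condition around it. Therefore $F'\to F$ is an unbranched finite cover, possibly disconnected.

Each vertex of $F'$ has a well defined name. The vertices over $\partial^+F$ correspond bijectively to the corners $v_1$ of the tiles, and those over $\partial^-F$ to the corners $v_4$. So by (b),
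\begin{equation}\label{eq:count}
\text{every name occurs equally often over $\partial^+F$ and over $\partial^-F$.}
\end{equation}

\subsubsection{Equalizing the boundary lengths}
Let $\ell_1,\ell_2,\dots$ be the numbers of edges in the boundary circles of $F'$, and let $\ell$ be a large common multiple of them. Cap the $j$-th circle with a disc having one cone point of order $\ell/\ell_j$. Since $\chi(F)<0$ and $\ell$ is large, each component becomes a closed hyperbolic orbifold. By Selberg's lemma it is finitely covered by a surface.

Remove the preimages of the discs from these surfaces, and take copies so that the degree is the same over all components of $F'$. We obtain a finite cover $F''\to F'$ in which every boundary circle has $\ell$ edges. We lift the names to $F''$. Since the degree is constant, \eqref{eq:count} still holds.

\subsubsection{Closing up}
Along a boundary circle of $F''$, the names read $\alpha,\sigma\alpha,\sigma^2\alpha,\dots$, so the circle carries one $\sigma$-orbit of names. All circles have the same length. By \eqref{eq:count}, each orbit is thus carried by as many circles over $\partial^+F$ as over $\partial^-F$. We pair these circles and glue each pair, respecting orientations and names.

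The result is a finite cover of $S$ with named vertices. Its set of vertices $Y$ is a finite right $\Sigma$-set. Let $f(y)=p(\alpha)$, where $\alpha$ is the name of $y$. The image of $f$ contains $o$, and by \eqref{eq:edge},
$$
f(ys)\in f(y)\,U\rho(s)U^2\qquad\text{for all }y\in Y,\ s\in\mc S .
$$
Given a neighborhood $V$, we can choose $U$ so that $U\rho(s)U^2\subset\rho(s)V$ for all $s\in\mc S$. Then $(Y,f)$ is a finite $V$-orbit, and Lemma \ref{lem:orbit} concludes the proof. \qed

\section{Perturbing Anosov representations}\label{sec:anosov}

We need the stability of Anosov representations in a form which is uniform over all finite covers. We obtain it by the usual argument with nested balls, in the manner of Sullivan \cite{Sul}.

\subsection{The Anosov condition}
Let $\G$, $\ms P$ and $(\gp,d)$ be as in Theorem \ref{D}. Realize $\Sigma$ as a cocompact Fuchsian group, and choose a $\Sigma$-equivariant map from $\mathbf H^2$ to $\Sigma$ with bounded fibers. For a unit tangent vector $v$, let $[v]\in\Sigma$ be the value of this map at the foot of $v$, and let $v^\pm$ be the ends of the geodesic through $v$. Let $h_t$ be the geodesic flow.

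The definition of \cite{Lab,GW} reads as follows. The representation $\rho$ is \emph{$\ms P$-Anosov with limit map $\xi$} if
\begin{itemize}
\item $\xi:\partial_\infty\Sigma\to\gp$ is continuous and equivariant, and sends distinct points to transverse flags;
\item writing $z(v)=\xi([v]^{-1}v^+)$, the differential of $\rho([v]^{-1}[h_tv])$ at $z(h_tv)$ tends to $0$ as $t\to+\infty$, uniformly in $v$.
\end{itemize}

\begin{proposition}{\sc[Uniform stability]}\label{pro:anosov}
Let $\rho$ be $\ms P$-Anosov and $\zeta>0$. If $U$ is small enough, the monodromy $\rho'$ of any $U$-approximation $\phi$ of $\rho$ is $\ms P$-Anosov, and its limit map $\xi'$ satisfies
\begin{equation}\label{eq:close}
d\big(\phi(\gamma)^{-1}\xi'(\gamma z),\xi(z)\big)\leq\zeta\qquad\text{for all }\gamma\in\Sigma,\ z\in\partial_\infty\Sigma .
\end{equation}
\end{proposition}

\subsection{Proof of Proposition \ref{pro:anosov}}

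\subsubsection{Choosing constants}
All balls are closed. For fixed $T$, the element $[v]^{-1}[h_Tv]$ takes finitely many values. We can thus find $T>0$ and a small $r>0$ such that $\rho([v]^{-1}[h_Tv])$ is $\frac14$-Lipschitz on the convex ball $B(z(h_Tv),r)$ for all $v$. This map sends $z(h_Tv)$ to $z(v)$.

Let $\Delta$ be the finite set of all $[v]^{-1}[v']$, where the feet of $v$ and $v'$ are at distance at most $T+1$. After decreasing $\zeta$, we may assume that $\zeta<r$, and that $\rho(\delta)B(z,\zeta)\subset B(\rho(\delta)z,r/4)$ for all $\delta\in\Delta$ and $z\in\gp$. The pairs $([v]^{-1}v^+,[v]^{-1}v^-)$ stay in a compact set of pairs of distinct points. We may therefore also assume that two flags which are $\zeta$-close to $z(v)$ and $z(-v)$ respectively are transverse.

By \eqref{eq:local}, for $U$ small enough we have the following.
\begin{enumerate}
\item\label{s1} The map $\phi([v])^{-1}\phi([h_Tv])$ is $\frac12$-Lipschitz on $B(z(h_Tv),r)$, and sends the center to within $\zeta/2$ of $z(v)$.
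\item\label{s2} For $\gamma\in\Sigma$ and $\delta\in\Delta$, the maps $\phi(\gamma)^{-1}\phi(\gamma\delta)$ and $\rho(\delta)$ are uniformly $r/4$-close on $\gp$.
\end{enumerate}

\subsubsection{The limit map}
Put $B_s(v)=\phi([v])\,B(z(v),s)$. By \ref{s1}, for $\zeta\leq s\leq r$ the sets $B_s(h_{nT}v)$ decrease with $n$, and their diameters tend to $0$. Their intersection is a point $\eta(v)$, independent of $s$, and $\eta(h_Tv)=\eta(v)\in B_\zeta(v)$.

Assume that the feet of $v$ and $v'$ are at distance at most $T+1$, and that $\xi([v]^{-1}v'^+)$ is within $r/4$ of $z(v)$. Then \ref{s2} gives
\begin{equation}\label{eq:nest}
\eta(v')\in B_\zeta(v')\subset B_r(v).
\end{equation}
If $v^+=v'^+$, then for every large $n$ we can apply \eqref{eq:nest} to $h_{nT}v$ and to $h_{n'T}v'$ for a suitable $n'$. Hence $\eta(v')=\eta(v)$, and we may define $\xi'(v^+)=\eta(v)$. For fixed $n$ and $v'$ close to $v$, we can apply \eqref{eq:nest} to $h_{nT}v$ and $h_{nT}v'$. Hence $\xi'$ is continuous. It is $\rho'$-equivariant because $\phi$ is.

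Taking $v$ with $[v]=\gamma$ and $v^+=\gamma z$, the inclusion $\eta(v)\in B_\zeta(v)$ gives \eqref{eq:close}. The same inclusion for $v$ and $-v$ shows that $\xi'(v^+)$ and $\xi'(v^-)$ are transverse.

\subsubsection{Contraction}
By \ref{s1}, the differential of $\phi([v])^{-1}\phi([h_{nT}v])$ at the point $\phi([h_{nT}v])^{-1}\xi'(v^+)$ has norm at most $2^{-n}$. Intermediate times change this bound by a constant factor. Write $[v]=[v]'\delta$, with $[v]'\in\Sigma'$ and $\delta$ in a fixed finite transversal. Then $\phi([v])=\rho'([v]')\phi(\delta)$, and the finitely many $\phi(\delta)$ again cost only a constant factor. So $\rho'$ satisfies the contraction condition. \qed

\section{A stable surface group over a non-archimedean field}\label{sec:model}

In this section $k$ is a non-archimedean local field with ring of integers $\mc O$, and $\lambda\in k$ satisfies $|\lambda|>1$. Vector spaces carry the supremum norm in some basis, and operators carry the operator norm, which is ultrametric. We build a representation whose norm records word length exactly, and show that this growth survives perturbation.

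\subsection{Right-angled Coxeter groups}
Let $\ms W$ be the right-angled Coxeter group of a finite graph. It has an involution $s_i$ for each vertex $i$, and $s_i$ commutes with $s_j$ when $j$ lies in the set $\lk(i)$ of neighbors of $i$. Let $|w|$ denote word length. Let $N$ be the number of cliques of the graph, including the empty one.

\begin{proposition}{\sc[Exact growth]}\label{pro:cox}
There is a representation $r:\ms W\to\ms{GL}_N(k)$ such that $\|r(w)\|=|\lambda|^{|w|}$ for all $w\in\ms W$. In particular $r$ is faithful and discrete.
\end{proposition}

\begin{proof}
We linearize the classical automaton which recognizes reduced words. Take a basis $(e_C)$ indexed by the cliques, and put
$$
E_i\,e_C=\begin{cases}e_{\{i\}\cup(C\cap\lk(i))}&\text{if }i\notin C,\\0&\text{if }i\in C,\end{cases}
\qquad
F_i\,e_C=\begin{cases}0&\text{if }i\notin C,\\ e_{C\setminus\{i\}}&\text{if }i\in C.\end{cases}
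$$
Then $E_i^2=F_i^2=0$, $E_iF_iE_i=E_i$ and $F_iE_iF_i=F_i$. Hence $P_i=E_iF_i+F_iE_i$ is an idempotent, which acts as the identity on $E_i$ and $F_i$ from both sides. It follows that
$$
r_i=\lambda E_i+\lambda^{-1}F_i+(1-P_i)
$$
satisfies $r_i^2=P_i+(1-P_i)=1$.

Let $i$ and $j$ be adjacent. We have the following identities, in which both products vanish on the cliques not mentioned.
\begin{align*}
E_iE_je_C=E_jE_ie_C&=e_{\{i,j\}\cup(C\cap\lk(i)\cap\lk(j))}&&\text{if }i,j\notin C,\\
E_iF_je_C=F_jE_ie_C&=e_{\{i\}\cup((C\setminus\{j\})\cap\lk(i))}&&\text{if }i\notin C,\ j\in C,\\
F_iF_je_C=F_jF_ie_C&=e_{C\setminus\{i,j\}}&&\text{if }i,j\in C.
\end{align*}
So $r_i$ and $r_j$ commute, and $s_i\mapsto r_i$ defines a representation $r$.

The matrix $\lambda^{-1}r_i$ has entries in $\mc O$ and is congruent to $E_i$ modulo the maximal ideal. It thus remains to show that $E_{i_1}\cdots E_{i_n}$ is nonzero over the residue field when $w=s_{i_1}\cdots s_{i_n}$ is reduced. Let $\Des(w)=\{i: |s_iw|<|w|\}$ be the set of possible first letters of $w$. Two reduced words for the same element differ by commutations. Therefore $\Des(w)$ is a clique, and
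$$
\Des(s_iw)=\{i\}\cup(\Des(w)\cap\lk(i))\qquad\text{for }i\notin\Des(w).
$$
By induction, $E_{i_1}\cdots E_{i_n}e_\emptyset=e_{\Des(w)}\neq0$.
\end{proof}

We now take the graph to be a pentagon, so that $N=1+5+5=11$. Then $\ms W$ is the reflection group of a right-angled hyperbolic pentagon. Since $\det r_i=\pm1$, there is a surface group $\Sigma$ of finite index in $\ms W$ with $r(\Sigma)\subset\ms{SL}_{11}(k)$.

\subsection{Embedding the model}
Let $\mathbf G$ be as in Theorem \ref{E}. Put $\G=\mathbf G(k)$ and $\Lambda=|\lambda|^2$.

\begin{lemma}\label{lem:embed}
There are a representation $\rho:\Sigma\to\G$ and a constant $C_0\geq1$ such that
$$
C_0^{-1}\Lambda^{|\gamma|}\leq\|\Ad\rho(\gamma)\|\leq C_0\,\Lambda^{|\gamma|}\qquad\text{for all }\gamma\in\Sigma .
$$
\end{lemma}

\begin{proof}
The given component of the relative root system has type $A$, $B$, $C$, $D$ or $BC$. In the usual coordinates, its roots have the form $\sum n_i\epsilon_i$ with $n_i\in\mathbb Z$ and $\sum|n_i|\leq2$. The roots $\epsilon_i-\epsilon_j$, for $i\neq j$ at most $11$, are non-multipliable and form a Levi subsystem of type $A_{10}$.

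By \cite[Th\'eor\`eme 7.2]{BT}, a maximal split torus of $\mathbf G$ is a maximal torus of a split reductive $k$-subgroup whose roots are the non-multipliable relative roots. Our subsystem thus gives a $k$-morphism $\iota:\ms{SL}_{11}\to\mathbf G$. A diagonal matrix $t=\operatorname{diag}(t_1,\dots,t_{11})$ acts through $\iota$ by the scalar $\prod_{i\leq11}t_i^{n_i}$ on the root space of $\sum n_i\epsilon_i$. It acts trivially on the zero weight space and on the root spaces of the other components.

Put $\rho=\iota\circ r$, and use a basis of weight vectors to define the norm. By the Cartan decomposition, $r(\gamma)=\kappa t\kappa'$ with $\kappa,\kappa'\in\ms{SL}_{11}(\mc O)$ and $t$ diagonal. Proposition \ref{pro:cox}, applied to $\gamma$ and $\gamma^{-1}$, gives $\max|t_i|=|\lambda|^{|\gamma|}$ and $\min|t_i|=|\lambda|^{-|\gamma|}$. Hence $\|\Ad\iota(t)\|=\Lambda^{|\gamma|}$. The lemma follows because $\ms{SL}_{11}(\mc O)$ is compact.
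\end{proof}

\subsection{Stability}

\begin{proposition}{\sc[Perturbations keep their norm]}\label{pro:stable}
If $U$ is small enough, every $U$-perturbation $\phi$ of $\rho$ satisfies $\|\Ad\phi(\gamma)\|=\|\Ad\rho(\gamma)\|$ for all $\gamma\in\Sigma$.
\end{proposition}

\begin{proof}
Let $n=|\gamma|$, and choose a reduced word for $\gamma$ in $\ms W$. Write its prefix of length $j$ as $\gamma_jp_j$, where $\gamma_j\in\Sigma$ and $p_j$ lies in a fixed finite transversal containing $1$. Then $\gamma_0=1$ and $\gamma_n=\gamma$. For $i\leq j$, the length of $\gamma_i^{-1}\gamma_j$ differs from $j-i$ by a bounded amount. Put $A_j=\Ad\rho(\gamma_{j-1}^{-1}\gamma_j)$. By Lemma \ref{lem:embed}, there is $C>1$, independent of $\gamma$, such that
$$
\|A_{i+1}\cdots A_j\|\leq C\Lambda^{j-i}\quad\text{for }i\leq j,\qquad \|A_1\cdots A_n\|\geq C^{-1}\Lambda^n .
$$

The elements $\gamma_{j-1}^{-1}\gamma_j$ lie in a fixed finite set. By \eqref{eq:local}, for $U$ small enough and independent of $\gamma$,
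$$
\Ad\phi(\gamma)=A_1(1+\delta_1)\cdots A_n(1+\delta_n),\qquad\text{with }\|\delta_j\|<C^{-3}.
$$
Expand this product. A term containing $l\geq1$ of the $\delta_j$ contains $l+1$ runs of consecutive $A_j$, possibly empty. Its norm is therefore less than $C^{l+1}C^{-3l}\Lambda^n\leq C^{-1}\Lambda^n$. By the ultrametric inequality, the norm of the sum equals that of the remaining term $A_1\cdots A_n=\Ad\rho(\gamma)$.
\end{proof}

\section{Conclusion: proofs of the theorems of the introduction}\label{sec:wrap}

It only remains to put the previous sections together.

\subsection{Approximation}

\begin{proof}[Proof of Theorem \ref{B}]
By Proposition \ref{pro:rel} and Theorem \ref{theo:glue}, the restriction of $\rho$ to a finite index subgroup is approximable in every uniform lattice. By Lemma \ref{lem:perm}, so is $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Kim and Pansu prove the following for these groups \cite[Theorem 1]{KP}. In genus at least $2\dim(\G)^2$, every representation is a limit of Zariski dense ones, unless $\G$ is Hermitian, not of tube type, and the representation is maximal.

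Pass to a finite index subgroup of such a genus. This does not affect maximality, since the Toledo invariant and the Euler characteristic are both multiplied by the index. Zariski dense representations satisfy the hypothesis of Theorem \ref{B}, so Lemma \ref{lem:perm} gives the first assertion. The second is Proposition \ref{pro:counter} below.
\end{proof}

\subsection{Surface subgroups}

\begin{proof}[Proof of Theorem \ref{D}]
The Killing form identifies the Lie algebra of $\G$ with its dual. So a representation with discrete centralizer is approximable by Theorem \ref{B}. Apply Proposition \ref{pro:anosov} and take $g_\gamma=\phi(\gamma)^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{E}]
The group $\mathbf G(k)$ is totally disconnected. By Theorem \ref{B}, the representation of Lemma \ref{lem:embed} has a $U$-approximation $\phi$ in $\Gamma$, with $U$ as in Proposition \ref{pro:stable}. Its monodromy $\rho'=\phi|_{\Sigma'}$ satisfies
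$$
\|\Ad\rho'(\gamma)\|\geq C_0^{-1}\Lambda^{|\gamma|}.
$$
On the finitely generated group $\Gamma$, the function $\log\|\Ad(\cdot)\|$ is at most a constant times word length. Hence $\rho':\Sigma'\to\Gamma$ is a quasi-isometric embedding. It is injective because $\Sigma'$ is torsion free. Theorem \ref{A} is the case of the root system $A_{n-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{F}]
The group $\G=\operatorname{Aut}(\mc X)$ is locally compact, second countable and totally disconnected, so Theorem \ref{B} applies to the given action $\rho$. Fix a vertex $x_0$ and a number $R$. Apply \eqref{eq:local} to the ball of radius $R$ in $\Sigma$ and to the stabilizer of $x_0$. We obtain an approximation $\phi$ in $\Gamma$ such that
$$
d\big(\phi(\gamma)x_0,\phi(\gamma\delta)x_0\big)=d\big(x_0,\rho(\delta)x_0\big)\qquad\text{whenever }|\delta|\leq R .
$$
The map $\gamma\mapsto\phi(\gamma)x_0$ thus sends geodesics to $R$-local quasi-geodesics, with constants independent of $R$. For $R$ large, these are global quasi-geodesics with uniform constants \cite[Chapitre 3]{CDP}. So the monodromy is a quasi-isometric embedding into the hyperbolic group $\Gamma$. It is injective, and its image is quasiconvex.
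\end{proof}

\section{Appendix: representations which are not approximable}

We show that rigidity can obstruct approximation, so that Bowen's question has a negative answer if no hypothesis is made.

\subsection{Maximal representations in \texorpdfstring{$\ms{SU}(1,2)$}{SU(1,2)}}
The \emph{Toledo invariant} of a representation in $\ms{SU}(1,2)$ is the integral over the surface of the K\"ahler form of the complex hyperbolic plane, pulled back by an equivariant map. The representation is \emph{maximal} if the absolute value of this invariant is as large as possible. Cocompact Fuchsian representations in $\ms{SU}(1,1)$ are maximal. By Toledo's theorem \cite{Tol}, every maximal representation preserves a complex geodesic, on which it acts as a cocompact Fuchsian group. Its image is therefore non-abelian and reducible on $\mathbb C^3$.

\begin{proposition}\label{pro:counter}
There is a uniform lattice of $\ms{SU}(1,2)$ in which no maximal representation is approximable.
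\end{proposition}

\begin{proof}
There are uniform arithmetic lattices $\Gamma$ in $\ms{SU}(1,2)$ contained in a central division algebra $\mc A$ of degree $3$ over a number field $E\subset\mathbb C$, where $\mc A\otimes_E\mathbb C=M_3(\mathbb C)$; see for instance \cite{PY}. A proper $E$-subalgebra of $\mc A$ is a division algebra of dimension $1$ or $3$, so it is commutative. Thus every non-abelian subgroup of $\Gamma$ is irreducible on $\mathbb C^3$, and no maximal representation takes values in $\Gamma$.

It remains to see that, for $U$ small, the monodromy $\rho'$ of a $U$-approximation $\phi$ of $\rho$ has the same Toledo invariant as $\rho|_{\Sigma'}$. Represent points of the complex hyperbolic plane by negative vectors. The integral of the K\"ahler form over a triangle with geodesic sides and vertices $v_0,v_1,v_2$ is a fixed multiple of
$$
\arg\big(-\langle v_0,v_1\rangle\langle v_1,v_2\rangle\langle v_2,v_0\rangle\big)\in(-\pi/2,\pi/2).
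$$
Lift a one-vertex triangulation of the surface to the universal cover, so that its vertices are the elements of $\Sigma$, and fix a negative vector $v$. The two Toledo invariants are computed by summing these angles over the triangles modulo $\Sigma'$, for the maps $\gamma\mapsto\phi(\gamma)v$ and $\gamma\mapsto\rho(\gamma)v$. For an edge from $\gamma$ to $\gamma'$, put
$$
\theta(\gamma,\gamma')=\arg\frac{\langle\phi(\gamma)v,\phi(\gamma')v\rangle}{\langle\rho(\gamma)v,\rho(\gamma')v\rangle}.
$$
By \eqref{eq:local}, we have $|\theta|<\pi/3$ when $U$ is small. On each triangle, the difference of the two angles is congruent modulo $2\pi$ to the sum of $\theta$ over the three sides. Both numbers lie in $(-\pi,\pi)$, so they are equal. Since $\theta$ is antisymmetric and $\Sigma'$-invariant, these sums cancel over the closed surface.
\end{proof}

\end{document}
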